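\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\parskip=\medskipamount
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\head}[1]{\bigskip\textbf{#1}\par\nopagebreak}
\newcommand{\pf}{\textbf{Proof. }}

\title{On the entropy of the standard map at small parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the standard map has positive metric entropy for every sufficiently small parameter $k\neq0$. This is the near-integrable case of Sinai's conjecture. The orbits with positive Lyapunov exponent fill an area of at least $c|k|^{-3/2}e^{-\pi^2/\sqrt{|k|}}$.
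\end{abstract}

\maketitle

\head{1. Definitions}

(1.1) The standard map of $(\R/2\pi\Z)^2$ is
\[
f_k(x,y)=(x+y+k\sin x,\ y+k\sin x).
\]
For an area-preserving map $f$ put $\chi(z)=\lim\frac1n\log\|Df^n(z)\|$. By Pesin's formula \cite{Pe}, the entropy $h(f_k)$ with respect to area is the mean of $\chi$. Equivalently, it is the mean Lyapunov exponent at energy $0$ of the Schr\"odinger operator with potential $-2-k\cos x_n$. Sinai's conjecture \cite[p.~144]{Si} is that $h(f_k)>0$ for all $k\ne0$. We prove it for small $k$; the theorem is stated in \S9.

(1.2) All dynamical systems below are $C^\infty$ and preserve area and orientation. A diffeomorphism $g$ of $\R^2$ is a \emph{limit} of a set $\cS$ of surface maps if
\[
\Psi_j^{-1}F_j^{\,n_j}\Psi_j\to g\quad\text{in }C^\infty_{\rm loc},
\]
where $F_j\in\cS$, $n_j\geq1$, and the $\Psi_j$ are embeddings, with constant Jacobian, of discs exhausting $\R^2$. The set $\lim\cS$ of limits is closed and invariant under affine conjugation, and $\lim(\lim\cS)\subset\lim\cS$.

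(1.3) Let $\cH_m$ be the set of maps $(u_0,u_1)\mapsto(u_m,u_{m+1})$ defined by recurrences
\[
\gamma_{j-1}u_{j-1}+\gamma_ju_{j+1}=V_j(u_j),
\]
where the numbers $\gamma_j\neq0$ and the polynomials $V_j$, of degree at most $2$, are $m$-periodic in $j$.

(1.4) Let $f_\nu$, $\nu\in\R^d$, be a real-analytic family. A \emph{saddle} is a hyperbolic fixed point, and its \emph{multiplier} is its eigenvalue of modulus $>1$. Saddles are \emph{related} if the unstable manifold of each crosses the stable manifold of each transversally.

Suppose that, in analytic area-preserving coordinates $(t,p)$, an unstable and a stable arc are graphs $p=u(t,\nu)$ and $p=s(t,\nu)$. Suppose also that $u-s$ has a nondegenerate critical point in $t$, with critical value $\Phi(\nu)$. Where $\Phi=0$ we speak of a \emph{quadratic tangency}. Several tangencies are \emph{independent} if their differentials $d\Phi$ are linearly independent.

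\head{2. Earlier theorems}

(2.1) For large $k$, Bourgain \cite{B} obtained a positive mean exponent at almost every energy, which leaves energy $0$ undecided. The inequality $h(f_k)>0$ for all large $k$ is due to OpenAI \cite{O}, and Slijep\v cevi\'c \cite{Sl} showed that $h(f_k)=\log k+O(1)$. These two proofs start from the strong expansion of $f_k$ on most of the torus.

For small $k$, most of the torus is filled by invariant circles. There positive entropy was known for certain perturbations of $f_k$ outside the family (Berger and Turaev \cite{BT}).

We borrow ideas from \cite{O,Sl,BT}, as indicated below. The results we quote are the following.

(2.2) (Lazutkin's formula, proved by Gelfreich \cite{G}; see \cite{Su} for $\Theta\ne0$.) As $k\to0^+$, the separatrices of the saddle $(0,0)$ of $f_k$ meet, at their first intersection with $x=\pi$, at the angle
\[
(\pi|\Theta|+o(1))\,k^{-1}e^{-\pi^2/\sqrt k},\qquad|\Theta|=1118.82\ldots
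\]

(2.3) (Moser \cite{M}.) Near a saddle, an analytic map has analytic area-preserving coordinates in which it is $(\xi,\eta)\mapsto(\Lambda\xi,\eta/\Lambda)$, with $\Lambda=\Lambda(\xi\eta)$. They depend analytically on parameters.

(Fontich and Sim\'o \cite{FS}.) Suppose that $f_h={\rm id}+hX+O(h^2)$ on a fixed complex neighbourhood of a saddle with multiplier $e^h$. Then, as $h\to0$, the normalizing changes of variables are holomorphic and uniformly bounded on a fixed bidisc.

(2.4) (Moser's twist theorem; see \cite{H}.) An exact area-preserving $C^{10}$-small perturbation of an integrable twist map of an annulus has an essential invariant circle.

(2.5) (Turaev \cite{T}.) Compositions of maps $(x,y)\mapsto(y,-x+V(y))$, with $V$ a polynomial, are $C^\infty_{\rm loc}$-dense among the area- and orientation-preserving diffeomorphisms of $\R^2$.

In \S\S3--5 we construct an open set $\cO$ of disc maps with positive entropy. In \S\S6--9 we show that every $f_k$ with $k\ne0$ small has many rescaled iterates in $\cO$. The idea of importing entropy through a rescaled iterate is taken from \cite{BT}. Here it has to be carried out without changing the map.

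\head{3. A model map}

The aim of \S\S3--5 is the following statement.

(3.1) \emph{There are a diffeomorphism $g$ of $\R^2$, a closed round disc $B$ and a $C^{10}(B)$-neighbourhood $\cO$ of $g$ such that every $f\in\cO$ has an invariant topological disc $\Omega\subset B$ in which $\{\chi\geq1\}$ has area at least $1/2$.}

In these three sections $c,C,C_i,L',L,\theta,\ell,M$ are absolute constants. After them we choose $\ve$ small, then $N$ large, then $\cO$ small.

Let $Q=[0,1]^2$ and $l=1+2\ve$. For the integers $i$ with $0<il<N-2$ put
\[
g_i(x,y)=\Big(Nx-il-s_iy,\ \frac{y+il}N\Big),\qquad s_i=N^{-20}\Big(\frac{il}N\Big)^3. \tag{3.2}
\]
The strips $Q\cap g_i^{-1}Q$ are disjoint and cover all of $Q$ except an area of at most $3\ve$. Near the $i$-th strip, $g_i$ is obtained by applying in turn the maps
\[
(x+y/N,\,y),\quad(1-y,\,x),\quad(x+Ny-1\bmod l,\ y),\quad(x,\,y-x/N),\quad(x-\psi(y),\,y).
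\]
Here $\psi$ is $C^{12}$-small and equals $s_i(Ny-il)$ near $[il/N,(il+1)/N]$.

Each factor extends from a neighbourhood of $Q$ to a diffeomorphism supported in a disc $\Omega_0\supset Q$, independent of $N$, with $|\Omega_0\setminus Q|\leq C\ve$.
\begin{itemize}
\item For the three small shears, cut off their Hamiltonians.
\item For the rotation, interpolate to the identity in action-angle coordinates on a thin symmetric collar.
\item For the third factor, cut it off near the boundary of the annulus $(\R/l\Z)\times[-\ve/2,1+\ve/2]$. Embed this annulus in the plane, preserving area, by the identity near $Q$ together with a thin band passing round the top of $Q$. The formula then holds whenever a point and its image are both near $Q$.
\end{itemize}
Let $g$ be the product of these extensions and of an integrable twist supported in a thin annulus surrounding $\Omega_0$. Then $g=g_i$ near the $i$-th strip, and $\|g^{\pm1}\|_{C^{10}(B)}\leq N^{11}/2$ on a large disc $B$.

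By (2.4), each $f\in\cO$ has an invariant disc $\Omega\supset Q$ with $|\Omega\setminus Q|\leq C\ve$. Let $\PP$ be normalized area on $\Omega$. On $\Omega$, the Lipschitz constants of $f^{\pm n}$ and their derivatives up to order $10$ are at most $N^{C_0n}$.

We describe iterates in cross form, as in \cite{PY}. A \emph{branch of length $n$} is a pair of smooth functions $X,Y:Q\to(0,1)$ such that
\[
f^n\big(X(x',y),y\big)=\big(x',Y(x',y)\big).
\]
Since $f$ preserves area, $D:=X_{x'}=Y_y\neq0$. The domain of the branch is a vertical strip and its image is a horizontal strip. The domain is a component of $Q\cap f^{-n}Q$, so different branches of the same length have disjoint domains and disjoint images.

The \emph{width} of a branch is $\sup|D|$. Its \emph{norm} is the supremum of $|X_y|$, of $|Y_{x'}|$, and of the moduli of the derivatives of orders $1,\dots,4$ of $X_y$, $Y_{x'}$ and $\log|D|$. The $g_i$ persist as branches of $f$ of length $1$, called \emph{elementary}. A branch is \emph{regular} if it is elementary, or if $n\geq2$ and
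\[
\text{width}\leq\tfrac12N^{-n/2},\qquad\text{norm}\leq\tfrac1{100}(1-2^{-n}). \tag{3.3}
\]
Elementary branches also satisfy (3.3).

Let $W_1,W_2$ be regular branches, with lengths $n_i$, widths $d_i$ and functions $X^i,Y^i,D_i$.

(3.4) \emph{$W_1$ followed by $W_2$ is a regular branch, of width between $d_1d_2/2$ and $2d_1d_2$. Its $Y_{x'}$ and $\partial_{x'}\log|D|$ differ from those of $W_2$ by $O(d_2)$.}

(3.5) \emph{Let $F=f^m$, let $z$ lie in the image of $W_1$ and $Fz$ in the domain of $W_2$, and put}
\[
\Delta=\det\big(DF(z)(1,Y^1_{x'}),\ (X^2_y,1)\big).
\]
\emph{Let $K\geq2$ bound $\|F\|_{C^5(Q)}$, $1/|\Delta|$ and the inverse distances from $z$ and $Fz$ to $\partial Q$. Suppose $K^{C_1}d_i\leq4^{-n_i}$ for $i=1,2$. Then this orbit segment belongs to a branch of length $n=n_1+m+n_2$ which has width at most $2Kd_1d_2$ and satisfies the norm bound in \textup{(3.3)}.}

\pf Write a point of the image of $W_1$ as $(u,Y^1(u,y))$, and let $F=(F_1,F_2)$. We have to solve
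\[
G(u,x',y):=F_1(u,Y^1(u,y))-X^2(x',v)=0,\qquad v=F_2(u,Y^1(u,y)).
\]
At the given point $G_u=\Delta$. Up to order $5$, the derivatives of $G$ are $O(K^C)$. Those involving $y$ are $O(K^Cd_1)$, and those involving $x'$ are $O(K^Cd_2)$. So if $C_1$ is large, the solution $u(x',y)$ exists on all of $Q$ and stays within $K^C(d_1+d_2)$ of its given value. Moreover, the derivatives of $u$, $v$ and $\log|G_u|$ are $O(K^Cd_1)$ if they involve $y$, and $O(K^Cd_2)$ if they involve $x'$. The new branch is
\[
X=X^1(u,y),\qquad Y=Y^2(x',v),\qquad D=D_1D_2/G_u .
\]
Thus $X_y$, and the pure $y$-derivatives of $X_y$ and $\log|D|$, differ from those of $W_1$ by $O(K^Cd_1)\leq4^{-n_1}/100$. The symmetric statement holds for $Y_{x'}$, the variable $x'$ and $W_2$. All other terms in the norm are $O(K^C(d_1+d_2))\leq1/200$. Since $1-2^{-n_i}+4^{-n_i}\leq1-2^{-n}$, this gives (3.5).

For (3.4) take $F={\rm id}$. Then $|G_u-1|\leq10^{-4}$, and $u$ exists and is unique by contraction. The same estimates hold with an absolute constant in place of $K^C$. \qed

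\head{4. Two estimates}

For $z\in\Omega$ and integers $a<b$, write $a\sim b$ if $f^az$ lies in the domain of a regular branch of length $b-a$. By (3.4), $a\sim b\sim b'$ implies $a\sim b'$. A \emph{chain} is a set of integers any two of which are related by $\sim$. An interval of $m$ integers is a \emph{bridge} if it contains a chain omitting at most $4\theta m$ of its points.

The scheme of this section and the next comes from \cite{O}; see also \cite{Sl}. It consists of a product estimate across bridges, an exclusion of cancellations by a polynomial relation at many scales, and a balance over scales with a capped loss. The statements in those papers concern the sine map on the whole torus, so we prove what we need.

(4.1) \emph{Let $m\geq1/\theta$. Let $A$ and $A'$ be events determined by the relation $\sim$ on the times within $4\theta m$ of $0$ and of $m$, respectively. Then}
\[
\PP\big(A\cap A'\cap\{[0,m)\text{ is a bridge}\}\big)\leq C\,\PP(A)\PP(A')+CmN^{-\theta m}.
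\]

\pf Let $Z$ be the event that the orbit is within $N^{-\theta m}$ of $\partial Q$ at one of the times mentioned. Then $\PP(Z)\leq CmN^{-\theta m}$.

Choose $a\in[0,20\theta m)$, $t\in[m/3,2m/3]$ and $b\in[m-20\theta m,m)$ at random. On a bridge, $a\sim t\sim b$ with probability at least $1/3$. So it suffices to bound the measure of $(A\cap A'\setminus Z)\cap\{a\sim t\sim b\}$ for fixed $a,t,b$.

Let $z\notin Z$ and $|f^az'-f^az|\leq N^{-m/8}$. If $\theta$ is small, then $z$ and $z'$ have the same relation $\sim$ on the times within $4\theta m$ of $0$. Indeed, let $s<s'$ be two such times. The segment from $f^sz$ to $f^sz'$ misses $\partial Q$. If it lies in $Q$, then its image under $f^{s'-s}$ also misses $\partial Q$, so it cannot cross the boundary of the domain of a branch.

Let $W$ be a regular branch of length $t-a$, and $d_W\leq N^{-m/8}$ its width. Let $S_W$ be the set of heights $y$ at which the domain of $W$ meets $f^a(A\setminus Z)$. At these heights the whole horizontal section of the domain lies in $f^aA$. Hence $\sum_Wd_W|S_W|\leq C\PP(A)$.

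In the same way, vertical sections of the images of the regular branches $W'$ of length $b-t$ give sets $S'_{W'}$ with $\sum d_{W'}|S'_{W'}|\leq C\PP(A')$.

On the branch $W$ followed by $W'$, area is $|D|\,dx'dy\leq2d_Wd_{W'}\,dx'dy$. Our event requires $y\in S_W$ and $x'\in S'_{W'}$. Summing over $W$ and $W'$ gives the result. \qed

(4.2) \emph{For every $m\geq1$ the following holds outside an event of probability at most $N^{-m/2}$. Let $\cC^-\subset[-Lm,-m)$ and $\cC^+\subset[m,Lm)$ be chains omitting at most $\theta m$ points from each interval $[im,(i+1)m)$ in these two ranges. Then $a=\min\cC^-$ and $b=\max\cC^+$ satisfy $a\sim b$.}

\pf Take $L'$ large, $L=20C_1L'$ and $n=L'm$. The constants $C$ in this proof do not depend on $L'$. Discard the orbits that come within $N^{-m}$ of $\partial Q$ at a time in $[-2m,2m]$. Fix the sets $\cC^\pm$, which can be done in at most $4^{Lm}$ ways. Translate time so that $\min\cC^+=0$, and put $s_0=\max\cC^-\geq-4m$.

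A \emph{step} $t\to t'$ is a pair of consecutive times of one chain, directed away from $0$. It is \emph{long} if its length is at least $2$, and otherwise it is elementary. The long steps have total length at most $4\theta Lm$.

Define $\Delta$ as in (3.5), using the branches on $[a,s_0]$ and $[0,b]$. If $|\Delta|\geq N^{-2n}$, then (3.5) applies with $K=N^{2n}$. By (3.4), each elementary step contributes a factor of at most $3/N$ to $d_1d_2$. So the new branch is regular, and $a\sim b$.

It remains to bound the probability that $|\Delta|<N^{-2n}$. Fix a horizontal line in $Q$ at time $0$, and write $z_t(\tau)=(x_t,y_t)=f^t(\tau,y_0)$. Let $T$ be the set of remaining $\tau$ for which $\cC^\pm$ are chains and $|\Delta|<N^{-2n}$. We shall show that
\[
|T|\leq2^{Lm}(CN^{-1/3})^{n/8}. \tag{4.3}
\]
By Fubini's theorem, this proves (4.2) for large $L'$ and $N$.

\emph{Intervals.} Let $\tau\in T$. For $t\in\cC^+$, let $J_t\ni\tau$ be the section of the domain of the branch on $[0,t]$ by our line, and put $w_t=x_t$. Here $J_0=[0,1]$.

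On the other side, fix $s_1\in\cC^-$ with $C_2m\leq s_0-s_1\leq(C_2+2)m$, where $C_2$ is large. For $t\in\cC^-$ with $t\leq s_1$, let $(X,Y)$ be the branch on $[t,s_0]$, and consider the equation
\[
y_{s_0}(\tau)=Y(x_{s_0}(\tau),y).
\]
Since $\Delta$ is small, (3.4) shows that $(1,Y_{x'})$ is carried to a nearly vertical vector at time $0$. So the $\tau$-derivative of the difference of the two sides has modulus at least $N^{-Cm}$. As in the proof of (3.5), the solution $\tau(y)$ exists for all $y\in[0,1]$. The derivatives of $\log|d\tau/dy|$ and of $x_t$ in $y$ differ negligibly from those of $\log|D|$ and $X$. Put $J_t=\tau([0,1])$ and $w_t=y_t$. From now on we use only the backward steps beyond $s_1$.

Put $\delta_t=|J_t|$. On both sides, $w_t$ maps $J_t$ onto $[0,1]$, and
\[
|w_t'|\asymp\delta_t^{-1},\qquad|w_t^{(i)}|\leq C\delta_t^{-i}\quad(i\leq4).
\]
The other coordinate of $z_t$ is a function of $w_t$, and its derivative $p_t$ has $C^3$ norm at most $1/50$.

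The ratio $\delta_t/\delta_{t'}$ is comparable to $N$ for an elementary step. It lies between $cN^{r/2}$ and $CN^{C_0r}$ for a step of length $r$. Also $\delta_{s_1}\geq N^{-Cm}$ and $\delta_a,\delta_b<N^{-n}$. On each side, the intervals $J_t$ obtained from all $\tau\in T$ are nested or disjoint.

\emph{Slopes.} Let $e=(0,1)$ for $t\geq0$ and $e=(1,0)$ for $t<0$. Define $q_t(\tau)$ by
\[
Df^{-t}(z_t)\frac{e}{\det(z_t',e)}=(q_t,1).
\]
Then $q_0=0$, and the smallness of $\Delta$ gives
\[
|q_b-q_a|\leq N^{Cm-2n}\quad\text{on }T. \tag{4.4}
\]
For a step $t\to t'$, let $Z$ be the $X_y$ of its branch if it is a forward step, and the $Y_{x'}$ if it is a backward step. At time $t$ the two normalized vectors differ by $(q_{t'}-q_t)z_t'$. Comparing their $w_t$-components, we get
\[
q_{t'}-q_t=\pm(w_t')^{-2}\frac{Z}{1-p_tZ}. \tag{4.5}
\]
Put $\beta=N^{-21}$. On $J_{t'}$, the function (4.5) and its third derivative are bounded respectively by
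\[
\begin{array}{lll}
C\delta_t^2,&CN^{3C_0r}\delta_t^{-1}&\text{for a long step of length }r,\\[2pt]
C\beta\delta_t^2,&C\beta\delta_t^{-1}&\text{for an elementary forward step},\\[2pt]
\beta N^{-3}\delta_t^2,\quad&\beta N^{-3}\delta_t^{-1}\quad&\text{for an elementary backward step}.
\end{array}
\]
The last two lines hold because $g_i$ has $X_y=s_i/N$ and $Y_{x'}=0$, and $\cO$ is chosen after $N$. Finally, $|q_{s_1}'''|\leq N^{Cm}$ on $J_{s_1}$.

\emph{Clean times.} Put $C_3=6C_0+30$ and $\rho_t=-\log_N\delta_t$. Call $t\in\cC^+$ \emph{clean} if $n/4\leq\rho_t\leq n/2$ and if $|\rho_t-\rho_u|\geq C_3r$ for every long step $u\to u'$ of length $r$, on either side. The two steps adjacent to a clean time are elementary.

The intervals of radius $2C_3r$ about these $\rho_u$ have total length at most $16C_3\theta Lm$, which is at most $n/100$ for small $\theta$. Every other point of $[n/4+2,n/2]$ lies in $[\rho_t,\rho_{t+1}]$ for a clean $t$. So each $\tau\in T$ has at least $n/8$ clean times. Split $T$ into at most $2^{Lm}$ parts $T'$ according to the set of clean times.

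Fix $T'$, a clean time $t$ and one of the intervals $J=J_t$. Put $\delta=|J|$. For $\tau\in T'\cap J$, let $J^-$ be the last of its backward intervals that has length at least $\delta$. The next backward step is elementary, because $t$ is clean. So $|J^-|\leq CN\delta$. Each $J^-$ contains an endpoint of $J$, and by nesting only boundedly many $J^-$ occur.

Expand $q_b-q_a$ as a sum of the terms (4.5) and of $q_{s_1}$, with signs. On $J\cap J^-$, replace $q_{s_1}$ and the terms from the steps leading to $J$ and $J^-$ by their Taylor polynomials of degree $2$. Drop all later steps except $t\to t+1$. The errors on $T'$ are as follows.
\begin{itemize}
\item An earlier long step gives at most $C\delta^3\delta_u^{-1}N^{3C_0r}\leq C\delta^2(\delta/\delta_u)^{1/2}$, and a later one at most $C\delta_u^2$. The $\delta_u$ decrease geometrically, so the sum is $O(\delta^2N^{-C_3})$.
\item The elementary steps give $O(\beta\delta^2/N)$ in total.
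\item The errors $\delta^3N^{Cm}$ from $q_{s_1}$ and $N^{Cm-2n}$ from (4.4) are smaller still if $L'$ is large.
\end{itemize}

The step ending at $t$ is elementary. So (3.4) gives $|x_t'|=\delta^{-1}(1+O(1/N))$ on $J$, and $x_t=\xi+O(1/N)$ for an affine coordinate $\xi\in[0,1]$ on $J$. By (3.2), the term from $t\to t+1$ is $\pm\beta\delta^2(\xi^3+O(1/N))$. Hence there is a polynomial $P$ of degree at most $2$, depending only on $J$ and $J^-$, such that
\[
|\xi^3-P(\xi)|\leq C/N\quad\text{on }T'\cap J\cap J^- .
\]
This inequality defines at most three intervals, of total length $O(N^{-1/3})$. Therefore the intervals $J_{t+1}\subset J$ that meet $T'$ have total length at most $CN^{-1/3}|J|$. Applying this at each clean time gives (4.3). \qed

\head{5. Lyapunov exponents}

We now prove (3.1). For a given orbit, let $G_n$ be the set of times $t$ with the following property. For every $1\le m\leq n$, more than half of the $s\in(t,t+m]$ satisfy $t\sim s$, and more than half of the $s\in[t-m,t)$ satisfy $s\sim t$.

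The sets $G_n$ decrease. Two times of $G_n$ at distance at most $n$ are related, since otherwise they would both be related to a common intermediate time. We claim that
\[
\PP(0\notin G_n)\leq C\ve\quad\text{for all }n. \tag{5.1}
\]
This implies (3.1). Indeed, if $0\in\bigcap G_n$, then $0\sim n$ for infinitely many $n$, and for these $n$ we have $\|Df^n\|\geq1/|D|\geq N^{n/2}$.

\pf Choose integers $\ell\geq3/\theta$ and $M\geq120L\ell/\theta$. Put $n_j=M^j$ and $G^j=G_{2n_j}$. The \emph{windows} of level $j$ are the intervals $[in_j,(i+1)n_j)$. Let $\Upsilon_j(i)$ be the fraction of the $i$-th window that lies outside $G^j$. It is determined by $\sim$ on the windows $i-2,\dots,i+2$.

A window is \emph{good} if $\Upsilon_j\leq\theta$, \emph{bad} otherwise, and \emph{very good} if $\Upsilon_j\leq\theta/2$. The points of $G^j$ in consecutive good windows form a chain. A \emph{switch} is a pair of adjacent windows, one good and one bad. A \emph{run} consists of $\ell$ consecutive good windows. At level $j$ put
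\begin{gather*}
p_j=\PP(\text{windows $0,1$ form a switch}),\qquad\phi_j=\EE\min(\Upsilon_j(0),\theta),\\
\sigma_j(r)=\PP(\text{windows $0,\dots,r-1$ contain no run}),\qquad F_j=\sigma_j(3\ell)-\sigma_j(3\ell+1).
\end{gather*}
A window fails to be very good with probability at most $2\phi_j/\theta$. The elementary strips have probability $1-O(\ve)$, so $p_0$, $\phi_0$ and $\sigma_0(3\ell)$ are $O(\ve)$.

Fix $j$, and consider only the range of windows $|i|\leq10\ell M$. Let $\cE_j$ be the event that one of the following occurs in this range.
\begin{itemize}
\item A switch and a window that is not very good lie at opposite ends of a bridge made of at least $\ell$ windows.
\item The conclusion of (4.2), with $m=3\ell n_j$ and the origin moved to the beginning of some window, fails.
\end{itemize}
By (4.1) and (4.2),
\[
\PP(\cE_j)\leq Cp_j\phi_j+CN^{-n_j}. \tag{5.2}
\]

The \emph{core} is the smallest interval of windows containing all the bad windows of the range. The \emph{large windows} are those of level $j+1$ with index $|i|\leq4\ell$. Outside $\cE_j$ we have four facts.

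(a) \emph{The core contains no run. If it is not empty, every window at distance more than $\ell$ from it is very good.}

Otherwise a stretch of good windows, with one or two adjacent bad ones, would be a bridge of the excluded kind.

(b) \emph{On a large window at distance at least $3n_{j+1}$ from the core, $G^{j+1}=G^j$. In particular such a window is good.}

Let $t\in G^j$ lie in it, and let $2n_j<m'\leq2n_{j+1}$. All points of $G^j$ in $(t,t+m']$ are related to $t$, and at most $2\theta m'$ points of this interval are outside $G^j$. The same holds to the left of $t$. This argument is valid on $\cE_j$ as well.

(c) \emph{If the core has at most $3\ell$ windows, all large windows are good.}

By (b) we may assume that the core is nonempty and within $3n_{j+1}$ of a large window. Put the origin at its beginning, and let $m=3\ell n_j$. By (4.2), the points of $G^j$ in the range and outside $[-Lm,Lm]$ form one chain.

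If $|t|\geq10Lm$, then $[-Lm,Lm]$ fills at most a quarter of any interval with endpoint $t$. So the argument of (b) gives $G^{j+1}=G^j$ on the large windows, outside $(-10Lm,10Lm)$. By (a), $\Upsilon_{j+1}\leq\theta/2+60L\ell/M\leq\theta$.

(d) \emph{The core contains no good large window.}

Since $G^{j+1}\subset G^j$, such a large window would contain a good window of level $j$. By (a) it would then contain a switch, and a bad window near each of its ends. One of these is at distance at least $n_{j+1}/3$ from the switch. The points of $G^{j+1}$ make the interval between them a bridge, which is excluded.

We deduce three inequalities:
\begin{align}
p_{j+1}&\leq CF_j+\PP(\cE_j), \tag{5.3}\\
\sigma_{j+1}(3\ell)&\leq\sigma_j(3\ell)-F_j+\PP(\cE_j), \tag{5.4}\\
\phi_{j+1}&\leq\phi_j+Cp_j. \tag{5.5}
\end{align}

For (5.3), suppose that the large windows $0,1$ form a switch and that $\cE_j$ does not occur. By (c) and (a), the range contains $3\ell$ consecutive windows without a run. By (d), it also contains a run. Slide the block towards the run. We find $3\ell+1$ consecutive windows which contain a run, while the first $3\ell$ or the last $3\ell$ of them do not. At a given position, each of these two events has probability $F_j$.

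For (5.4), suppose that the large windows $0,\dots,3\ell-1$ contain no run and that $\cE_j$ does not occur. One of the first $\ell$ and one of the last $\ell$ are bad. By (b), the core contains the large window $\ell+4$. By (a), the first $3\ell+1$ windows of level $j$ in it contain no run. This has probability $\sigma_j(3\ell+1)$.

For (5.5), suppose that the range contains no switch. Then its windows are all good or all bad. In both cases $\min(\Upsilon_{j+1}(0),\theta)$ is at most the average of $\min(\Upsilon_j(i),\theta)$ over $0\leq i<M$. In the first case this follows from (b).

Put $S_J=\sum_{j\leq J}p_j$. By (5.5), $\phi_j\leq C(\ve+S_J)$ for $j\leq J$. By (5.4), $\sum_{j\leq J}F_j\leq C\ve+\sum_{j\leq J}\PP(\cE_j)$. With (5.2), (5.3) and $1/N\leq\ve$, this gives
\[
S_{J+1}\leq C_4\ve+C_4(\ve+S_J)S_J,\qquad S_0\le C_4\ve.
\]
For small $\ve$, induction yields $S_J\leq2C_4\ve$ for all $J$. Hence $\PP(0\notin G^j)=\EE\Upsilon_j(0)\leq\phi_j/\theta\leq C\ve$. \qed

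\head{6. Use of tangencies}

Rescaling near tangencies is classical; see \cite{GTS}. We need a version in which the times spent near saddles serve as additional parameters.

Let $P_1,\dots,P_r$ be related saddles of an analytic family, with multipliers $\lambda_i$; repetitions are allowed. Take analytic area-preserving coordinates $(t,p)$ near $z\in W^s(P_1)$ and $(t',p')$ near $z'\in W^u(P_r)$, in which these arcs are $p=s(t,\nu)$ and $p'=u(t',\nu)$.

(6.1) \emph{For large $n_1,\dots,n_r$, the orbits from near $z$ to near $z'$ which make $n_i$ steps near $P_i$, and follow fixed transversal connections in between, form a graph}
\[
p=A(t,t',\nu),\qquad p'=B(t,t',\nu).
\]
\emph{On a fixed complex neighbourhood, $A-s$ and $B-u$ are holomorphic and exponentially small in $\min n_i$, and}
\[
\partial_tB=-\partial_{t'}A=(c+o(1))\prod\lambda_i(\nu)^{-n_i}.
\]
\emph{If $r=1$, then also $A=s+\lambda_1^{-n_1}(a+o(1))$ and $B=u+\lambda_1^{-n_1}(b+o(1))$. The functions $a,b,c$ of $(t,t',\nu)$ do not vanish.}

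\pf Let $r=1$. Transport the coordinates (2.3) to $z$ and $z'$ by iteration. Then $(t,\xi)$ are coordinates near $z$, and $(t',\eta')$ are coordinates near $z'$. The equations of the passage are
\[
\xi=\Lambda^{-n_1}\xi'(t',\eta'),\qquad\eta'=\Lambda^{-n_1}\eta(t,\xi),\qquad\Lambda=\Lambda(\xi\eta).
\]
By contraction, $\xi=\lambda_1^{-n_1}(\xi'(t',0)+o(1))$ and $\eta'=\lambda_1^{-n_1}(\eta(t,0)+o(1))$. The functions $\xi'(t',0)$ and $\eta(t,0)$ and their first derivatives do not vanish. This gives the expansions. The identity $\partial_tB=-\partial_{t'}A$ expresses preservation of area.

To join two passages at a transversal intersection, solve $B_1(t,w)=A_2(w,t')$ for the intermediate coordinate $w$. The new $\partial_tB$ is $\partial_tB_1\,\partial_wB_2/\partial_w(A_2-B_1)$, and the denominator has a nonzero limit. \qed

The ratios in the next statement are Palis's moduli \cite{Pa}.

(6.2) \emph{Let $P_0,\dots,P_m$, $m\geq1$, be related saddles of $f_{\nu_0}$, with $\lambda_0<0$. Put $\varrho_i=\log|\lambda_i|/\log|\lambda_0|$. Suppose that their invariant manifolds have a quadratic tangency at $\nu_0$, and that $d\Phi,d\varrho_1,\dots,d\varrho_m$ are independent there. Then $\cH_{m+1}\subset\lim\{f_\nu\}$.}

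\pf Moving along $\{\Phi=0\}$, we may assume that $\varrho_1(\nu_0)$ is irrational.

We first find parameters arbitrarily near $\nu_0$ with $m+1$ independent tangencies. Suppose that at $\nu_i$ we have tangencies $\Phi_0,\dots,\Phi_i$, with $i<m$, such that
\[
d\Phi_0,\dots,d\Phi_i,\ d\varrho_{i+1},\dots,d\varrho_m
\]
are independent. By the inclination lemma, which is contained in (6.1), we may assume that the last tangency is between $W^u(P_0)$ and $W^s(P_{i+1})$. This changes $\nu_i$ slightly, and $\Phi_i$ slightly in $C^1$.

Apply (6.1), with $r=1$, to arcs through transversal homoclinic points of $P_0$ and $P_{i+1}$. We obtain unstable and stable arcs which converge to the two tangent arcs, and whose critical value is
\[
\Phi_{i+1}=\Phi_i+\lambda_0^{-n}b_n(\nu)-\lambda_{i+1}^{-n'}a_{n,n'}(\nu).
\]
Here $b_n$ and $a_{n,n'}$ converge, on a complex neighbourhood of $\nu_i$, to functions without zeros. Choose the parity of $n$ so that $\lambda_0^{-n}b_n$ and $\lambda_{i+1}^{-n'}a_{n,n'}$ have the same sign. On the manifold $\{\Phi_0=\dots=\Phi_i=0\}$, the function $\Phi_{i+1}$ is then a nonvanishing multiple of
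\[
\varrho_{i+1}-n/n'+O(1/n'),
\]
where the error is in $C^1$. Let $n/n'\to\varrho_{i+1}(\nu_i)$. This gives $\nu_{i+1}$ near $\nu_i$ with the required independence.

Now fix such a parameter $\bar\nu$, with tangency points $z_i$, $i\in\Z/(m+1)$. Centre the coordinates $(t_i,p_i)$ at $z_i$. Let $2\kappa_i\neq0$ be the second derivative of $u-s$ there. Restrict $\nu$ to a slice on which the $\Phi_i$ are coordinates. Prescribe real numbers $a_i$ and $\gamma_i\neq0$.

Join $z_i$ to $z_{i+1}$ by a passage $(A_i,B_i)$ that visits $P_0$ and $P_1$. The group generated by $2\log|\lambda_0|$ and $2\log|\lambda_1|$ is as dense in $\R$ as we like if $\bar\nu$ is near $\nu_0$. The parity of the time at $P_0$ controls the sign of $\partial_tB_i$. So, along a sequence $\delta\to0$, we can choose all the times comparable to $\log(1/\delta)$ and such that
\[
\delta^{-1}\partial_tB_i(0,0,\bar\nu)\to\tilde\gamma_i,
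\]
with $\tilde\gamma_i$ as close to $\gamma_i$ as we like.

An orbit following these passages is a sequence $(t_j)$ such that
\[
E_j:=B_{j-1}(t_{j-1},t_j,\nu)-A_j(t_j,t_{j+1},\nu)=0 .
\]
By the implicit function theorem there are $\nu^*=\bar\nu+O(\delta^c)$ and an $(m+1)$-periodic sequence $t^*_j=O(\delta^c)$ at which $E_j=\delta^2a_j$ and $\partial_{t_j}E_j=0$. The times are $O(\log(1/\delta))$, so $\delta^{-1}\partial_tB_j$ still tends to $\tilde\gamma_j$ at this point. By Cauchy's estimates, every derivative of $E_j$ involving $t_{j\pm1}$ is $O(\delta)$. Substituting $t_j=t_j^*+\delta u_j$, we get
\[
\delta^{-2}E_j\to a_j+\kappa_ju_j^2+\tilde\gamma_{j-1}u_{j-1}+\tilde\gamma_ju_{j+1}.
\]
The coordinates $(t_0-t_0^*)/\delta$ and $-(p_0-A_0(t_0,t_1^*,\nu^*))/(\tilde\gamma_0\delta^2)$ have constant Jacobian and converge to $u_0$ and $u_1$. So the map defined by the limiting recurrence belongs to $\lim\{f_\nu\}$.

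Any recurrence (1.3) with all $\deg V_j=2$ can be brought to this form, with any given $\kappa_j\ne0$, by affine changes of the $u_j$ and multiplication of the equations by constants. The $\kappa_j$ converge as $\bar\nu\to\nu_0$. Since $\lim\{f_\nu\}$ is closed, (6.2) follows. \qed

\head{7. Generalized standard maps}

Let $\vp\not\equiv0$ be a real trigonometric polynomial with mean zero. On the cylinder $(\R/2\pi\Z)\times\R$ put
\[
S_K(x,y)=(x+y+K\vp(x),\ y+K\vp(x)).
\]

(7.1) \emph{The set $\lim\{S_K:K>0\}$ contains every area- and orientation-preserving diffeomorphism of $\R^2$, and in particular the map $g$ of \textup{(3.1)}.}

\pf \emph{Step 1.} We show that for all $a\in\R$ and $\gamma>0$ the element of $\cH_2$ given by
\[
u_j^2+a=v_j+\gamma v_{j-1},\qquad v_j^2+a=u_j+\gamma u_{j+1} \tag{7.2}
\]
is a limit. The reason is that, by time reversal, the single parameter $K$ tunes two folds at once.

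Let $x_*$ be a maximum point of $\vp$. Then $\vp(x_*)>0$, and $\vp(t)=\vp(x_*)-b(t-x_*)^d+\dots$ with $b>0$ and $d\ge2$. Choose $y_0,y_1$ near $x_*$ with $\vp'(y_0)=\gamma\vp'(y_1)\neq0$. For large $n$ there is a point $\bar y$ with $\vp'(\bar y)\neq0$ and
\[
2\vp(x_*)+\vp(y_0)+\vp(y_1)+(4n-4)\vp(\bar y)=0 .
\]
Fix such an $n\geq2$. Let $\bar x_j$ be the $4n$-periodic sequence equal to $x_*$ at $j=0,2n$, to $y_0$ at $n$, to $y_1$ at $3n$, and to $\bar y$ elsewhere. For large $K_0$ choose integers $m_j=K_0\vp(\bar x_j)/2\pi+O(1)$, following the same pattern, with sum zero over a period.

Let $K=K_0+O(1)$ and $\psi(x)=2x+K\vp(x)$, and consider
\[
x_{j+1}+x_{j-1}=\psi(x_j)-2\pi m_j .
\]
Choose integers $l_j$ with $l_{j+1}-l_j=m_j$; they are periodic. A solution $(x_j)$ gives the orbit $(x_j,\ x_j-x_{j-1}+2\pi l_j)$ of $S_K$.

Prescribe $t_i=x_{2ni}$ in a fixed complex disc about $x_*$. By the implicit function theorem, the remaining equations have a solution $x_j=\bar x_j+O(1/K)$. Write $x_{2ni+1}=A_i(t_i,t_{i+1})$, where $A_i$ depends on $i\bmod2$. By symmetry, $x_{2n(i+1)-1}=A_i(t_{i+1},t_i)$. All derivatives of $A_i$ are $O(1/K)$. By Cramer's rule,
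\[
\partial_2A_i=(1+o(1))\Gamma_i,\qquad\Gamma_i^{-1}=K^{2n-1}\vp'(\bar y)^{2n-2}\vp'(y_i),\qquad\Gamma_1/\Gamma_0=\gamma .
\]
The equations still to be solved are
\[
E_i:=\psi(t_i)-2\pi m_0-A_i(t_i,t_{i+1})-A_{i-1}(t_i,t_{i-1})=0 .
\]
On a constant sequence $t_i=t$, neither $E_i$ nor $\partial_{t_i}E_i$ depends on $i$. The latter equals $2+K\vp'(t)+O(1/K)$. It vanishes at a point $t_*$, continuous in $K$, with $t_*-x_*\asymp K^{-1/(d-1)}$. There $\kappa=\psi''(t_*)/2$ satisfies $|\kappa|\asymp K^{1/(d-1)}$, and $E_i=(K-K_0)\vp(x_*)+O(1)$.

Put $\delta=\Gamma_0/\kappa$. By the intermediate value theorem we can choose $K=K_0+O(1)$ so that $E_i=a\kappa\delta^2$ at $t_*$. Substitute $t_{2j}=t_*+\delta u_j$ and $t_{2j+1}=t_*+\delta v_j$, and divide by $\kappa\delta^2$. Since $K\delta\to0$, the equations tend to (7.2) as $K_0\to\infty$. The required coordinates are $(x_0-t_*)/\delta$ and $(x_1-A_0(x_0,t_*))/(\Gamma_0\delta)$.

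\emph{Step 2.} We show that the family (7.2) satisfies the hypothesis of (6.2) with $m=1$. Hence all of $\cH_2$ consists of limits.

Here and in Step 3 we use the implicit function theorem in $\ell^\infty$. If the linearized recurrence has no nonzero bounded solution, then a periodic orbit is hyperbolic and a heteroclinic orbit is transversal. By uniqueness and compactness, the continuation of an eventually periodic sequence is asymptotic to the corresponding periodic orbit.

Put $\gamma=e^3$ and $a=-3/4+e^2b$, with $e>0$ small. At each $j$ we take $(u_j,v_j)$ either near $(3/2,3/2)$ (first type), or of the form
\[
u_j=-\tfrac12+eW_j+e^2Z_j,\qquad v_j=-\tfrac12-eW_j+e^2Z_j
\]
(second type). At a site of the second type, (7.2) becomes
\[
2Z_j=W_j^2+b+e^2Z_j^2-\tfrac e2(v_{j-1}+u_{j+1}),\qquad4W_jZ_j=v_{j-1}-u_{j+1}.
\]
At $e=0$ the sites of the first type equal $(3/2,3/2)$ and are nondegenerate. At the others,
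\[
W_j^3+bW_j=\tfrac12(v_{j-1}-u_{j+1})\in\{0,\pm1\}. \tag{7.3}
\]
Take $b$ near $b_0=-3\cdot2^{-2/3}$. Let $P_1$ be the saddle with all sites of the first type. Let $P_0$ be the saddle with all sites of the second type and $W_j\approx\sqrt{-b}$.

At an interface between these two sequences, the right side of (7.3) is $\pm1$. For $b=b_0$ this equation has a simple root and a double root. The simple roots show that $P_0$ and $P_1$ are related.

For the double root, first solve the equations to the left and to the right of the interface site. The two equations at that site then describe an arc of $W^u(P_1)$ and an arc of $W^s(P_0)$. The double root is unfolded by $b$. So these arcs have a quadratic tangency, with $d\Phi\neq0$, along an analytic curve $b=b_0+O(e)$.

The trace at a fixed point $(u,v)$ is $(4uv-1)/\gamma-\gamma$. Along the curve this gives
\[
\lambda_1=(8+o(1))e^{-3},\qquad\lambda_0=(4b_0+o(1))e^{-1}<0,\qquad|\lambda_0|^3/\lambda_1\to54 .
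\]
Thus $\varrho_1<3$ and $\varrho_1\to3$ as $e\to0$. So $\varrho_1$ is not constant on the curve, and $d\Phi,d\varrho_1$ are independent at some point of it.

\emph{Step 3.} We show that $\cH_{m+1}\subset\lim\cH_m$ for $m\geq2$. Consider the $m$-periodic recurrences
\[
u_j^2=1+\alpha_ju_{j-1}+\beta_ju_{j+1},\qquad\prod\alpha_j=\prod\beta_j . \tag{7.4}
\]
They belong to $\cH_m$. Let $U$ be the connected parameter manifold on which $0<\alpha_0,\beta_0<2/3$ and the other coefficients lie in $(0,\delta)$, with $\delta$ small.

Call a sequence of signs $(\sigma_j)$ admissible if $\sigma_{j-1}$ and $\sigma_{j+1}$ are never both negative when $m\mid j$. By continuation from $\delta=0$, each admissible sequence gives a nondegenerate solution with ${\rm sgn}\,u_j=\sigma_j$, on all of $U$.

We use $m+2$ sign sequences of period $3m$. In one period they have no minus sign, or one minus sign at $i\in\{1,\dots,m\}$, or two minus signs at $1$ and $2$. They give related saddles of the third iterate. Denote the logarithms of the moduli of their multipliers by $L_+$, $L_i$ and $L_{12}$.

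We claim that the $m+1$ ratios of these functions have independent differentials outside a proper analytic subset of $U$. It suffices to check this at one point. Put $(\alpha,\beta)=s(\bar\alpha,\bar\beta)$, with all $\bar\alpha_j,\bar\beta_j$ near $1$, and let $s\to0$. The trace is
\[
\prod\frac{2u_j}{\beta_j}\cdot\Big(1-\sum\frac{\alpha_{j+1}\beta_j}{4u_ju_{j+1}}+O(s^4)\Big).
\]
In particular, the saddles with one minus sign have negative multipliers on all of $U$. Expanding $u_j$ from (7.4), we obtain
\[
\log|\lambda|=3m\log\frac1s+R+s\sum c_j\sigma_j+s^2\sum\big(e_j\sigma_j\sigma_{j+1}+e_j'\sigma_{j-1}\sigma_{j+1}\big)+O(s^3)
\]
in the $C^1$ norm in $(\bar\alpha,\bar\beta)$. Here $R$ is bounded and independent of the signs, and
\[
2c_j=\bar\alpha_{j+1}+\bar\beta_{j-1},\qquad4e_j=\bar\alpha_{j+1}\bar\beta_j+\bar\beta_{j-1}\bar\beta_j+\bar\alpha_{j+1}\bar\alpha_{j+2}.
\]
So $(L_+-L_i)/L_+$ and $(L_+-L_1-L_2+L_{12})/L_+$, multiplied by suitable functions of $s$, converge in $C^1$ to $c_i$ and $e_1$.

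At $\bar\alpha_j=\bar\beta_j=1$ the tangent space is $\sum d\bar\alpha_j=\sum d\bar\beta_j$. Variations with $d\bar\beta_{j-1}=d\bar\alpha_{j+1}$ give arbitrary $dc_j$. Now take $d\bar\alpha_2=1$, $d\bar\alpha_3=-1$, the other $d\bar\alpha_j=0$, and $d\bar\beta_{j-1}=-d\bar\alpha_{j+1}$. This gives $dc_j=0$ for all $j$, and $4\,de_1=2$. The claim follows.

Next take $\sigma_{-1}=\sigma_1=\sigma_n=-1$, with $n\geq4$, and all other $\sigma_j=1$ for $j\ne0$. Prescribe $u_0=t$ near $0$, and solve (7.4) for $j\neq0$. This gives an unstable and a stable arc of the saddle with no minus sign. Multiplied by $\beta_0$, the difference of their graphs is
\[
t^2-1-\alpha_0u_{-1}(t)-\beta_0u_1(t)=t^2+\alpha_0+\beta_0-1+O(\delta).
\]
So there is a quadratic tangency, with $d\Phi\ne0$, on a hypersurface $\Sigma_n$. Eliminate $\alpha_1$ by the product relation. Then the $\Sigma_n$ are graphs $\beta_0=1-\alpha_0+O(\delta)$ over a common open set, on which $\alpha_0$ is near $1/2$.

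The stable arcs for different $n$ are disjoint, and therefore so are the $\Sigma_n$. Hence no proper analytic subset of $U$ contains them all. So at some point of some $\Sigma_n$ the $m+1$ ratios are independent. Take $L_1$ as their common denominator. Some $m$ of them are independent together with $d\Phi$, and (6.2) applies.

\emph{Step 4.} By Steps 1--3, $\lim\{S_K\}$ contains all $\cH_m$ with $m\ge2$. So it contains the closure $\mathcal G$ of the group generated by the maps $(y,-x+V(y))$ with $\deg V\leq2$. This group contains $SL_2(\R)$, and the flows of the Hamiltonians $w^i$, $i\leq3$, for all linear forms $w$.

The Poisson brackets $\{w_1^i,w_2^3\}$ span a nonzero $SL_2$-invariant space of forms of degree $i+1$. By irreducibility they span all such forms. By the product and commutator formulas for flows, and induction, $\mathcal G$ contains the flows of all the $w^i$. So it contains all polynomial shears, and (2.5) completes the proof. \qed

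\head{8. Use of splitting}

Let $X$ be a real-analytic Hamiltonian vector field on a domain in the plane or the cylinder. Suppose that it has a saddle $O$, with eigenvalues $\pm1$, and a homoclinic loop. For $h$ in a set of positive numbers accumulating at $0$, let $f_h$ be a real-analytic exact area-preserving map such that
\[
f_h={\rm id}+hX+O(h^2)
\]
on a fixed complex neighbourhood of the closed loop. Suppose that $O$ is a saddle of $f_h$ with multiplier $e^h$.

(8.1) \emph{Assume that the two separatrices of $f_h$ that follow the loop meet, on their first turn and outside a fixed neighbourhood of $O$, at an angle $\vartheta_h\geq e^{-C/h}$. Then there is $c>0$ such that, for every sufficiently small $h$, the set $\{\chi\geq ch^2\}$ has area at least $c\,\vartheta_h/h$.}

We use Chirikov's observation \cite{C} that the return map near a split separatrix is locally a standard map, with a parameter depending on the distance to the separatrix. Sim\'o and Treschev \cite{ST} used it to produce stability islands. For us it means that a single map $f_h$ provides the whole parameter range needed in (7.1).

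\pf It suffices to show that every sequence $h\to0$ has a subsequence on which the conclusion holds with some $c$.

Take the coordinates (2.3), changing signs so that the loop leaves along $\xi>0$ and returns along $\eta>0$. Write $\Lambda=e^{h\omega(\xi\eta)}$. Then $\omega(0)=1$, and $\omega$ is uniformly bounded because $f_h={\rm id}+O(h)$. Put
\[
E=\int_0^{\xi\eta}\omega,\qquad t=\frac{\log\xi}{\omega},\qquad t'=-\frac{\log\eta}{\omega}.
\]
Then $dt\wedge dE=dt'\wedge dE=d\xi\wedge d\eta$. The map $f_h$ preserves $E$ and adds $h$ to both $t$ and $t'$. For $E>0$,
\[
t=t'+\log E+O(E|\log E|). \tag{8.2}
\]

Extend the coordinates $(t,E)$ along the loop by iteration. For bounded $nh$, the iterates $f_h^n$ approach the flow of $X$ on a complex neighbourhood of the loop. So there are fixed $T$ and $\sigma>0$ such that the complex box $|t-T|,|E|\leq2\sigma$ lands in the domain of the coordinates $(t',E)$. Write the transition map as
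\[
t'=t+\alpha(t,E),\qquad E'=E+\beta(t,E).
\]
It has Jacobian $1$. The functions $\alpha$ and $\beta$ are holomorphic, uniformly bounded and $h$-periodic in $t$. So their $j$-th Fourier coefficients are $O(q^{|j|})$, where $q=e^{-2\pi\sigma/h}$.

Let ${\rm Im}\,t=O(h)$ and $|E|\leq\sigma$. Then $\alpha_t$ and $\beta_t$ are $O(q/h)$. Using also $(1+\alpha_t)(1+\beta_E)-\alpha_E\beta_t=1$, we get
\[
\alpha=\tau+O(q+|E|),\qquad\beta(t,E)=\beta(t,0)+O(|E|q/h), \tag{8.3}
\]
where $\tau$ is a bounded real constant.

Let $\beta_j$ be the Fourier coefficients of $\beta(\cdot,0)$, and put $A=\max_{j\neq0}|\beta_j|$. At a point of the homoclinic orbit, $\beta=0$ and $|\beta_t|\geq c\vartheta_h$. Since $\vartheta_h\geq e^{-C/h}$, the harmonics beyond some fixed order contribute $o(h\vartheta_h)$ to $\beta$ and to $\beta_t$. Hence
\[
ch\vartheta_h\leq A\leq Cq,\qquad\log(1/A)\asymp1/h .
\]
By exactness, the two separatrices enclose zero algebraic area between a homoclinic point and its image. This means that $\int_0^h\beta(1+\alpha_t)\,dt=0$ at $E=0$. So $\beta_0=O(Aq/h)=o(A)$. Along a subsequence, therefore,
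\[
A^{-1}\beta(hx/2\pi,0)\to\vp(x)
\]
locally uniformly in $\mathbb C$, where $\vp\not\equiv0$ is a trigonometric polynomial with mean zero.

Take $T_h\in h\Z$ nearest to $T$. For an integer $n$ put $E_n=e^{-\tau-nh}$ and $K_n=2\pi A/(hE_n)$. Define a chart $\Psi_n(x,y)$ by
\[
t=T_h+\frac{hx}{2\pi},\qquad E=E_n\Big(1+\frac{hy}{2\pi}\Big).
\]
It has constant Jacobian, and $\Psi_n^{-1}f_h\Psi_n$ is the translation by $(2\pi,0)$. Suppose that $K_n$ stays in a compact subset of $(0,\infty)$, so that $n\asymp h^{-2}$. By (8.2) and (8.3), $f_h^n$ sends $(t,E)$ to
\[
\big(t+\log(E'/E_n)+o(h),\ E'\big),\qquad E'=E+A\vp(x)+o(A).
\]
Thus, with $S_K$ lifted to the plane,
\[
\Psi_n^{-1}f_h^n\Psi_n-S_{K_n}\to0 \tag{8.4}
\]
locally uniformly in $\mathbb C^2$, and uniformly in such $n$.

By (7.1) and the openness of $\cO$, there are a compact interval $I\subset(0,\infty)$ of positive length, an integer $r\ge1$ and an embedding $\Psi$ with constant Jacobian such that $\Psi^{-1}S_K^r\Psi\in\cO$ for all $K\in I$. Lift $\Psi$ to the plane. By (8.4), there is a fixed integer $l$ such that, for small $h$,
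\[
(\Psi_n\Psi)^{-1}f_h^{rn+l}(\Psi_n\Psi)\in\cO\quad\text{whenever }K_n\in I .
\]
By (3.1), each such $n$ gives a set $\Lambda_n\subset\Psi_n\Psi(B)$ on which $\chi\geq1/(rn+l)\geq ch^2$. Its area is at least $ch^2E_n\asymp hA\geq ch^2\vartheta_h$.

Since $K_{n+1}/K_n=e^h$, there are at least $c/h$ such integers $n$. For $0\leq j\leq ch^{-2}$, the set $f_h^j\Lambda_n$ is still in the normal form domain, and on it
\[
t'=T_h+\tau+jh+O(h),\qquad\log E=\log E_n+O(h).
\]
So these sets are disjoint when $j$ and $n$ run over the multiples of a large fixed integer. We obtain at least $ch^{-3}$ disjoint sets, of total area at least $c\vartheta_h/h$. \qed

\head{9. Application to the standard map}

The translation $x\mapsto x+\pi$ conjugates $f_k$ to $f_{-k}$, so let $k>0$. Write $k=4\sinh^2(h/2)$. Then $e^h$ is the multiplier of the saddle $(0,0)$, and $1/h=1/\sqrt k+O(\sqrt k)$.

In the variables $x$ and $Y=y/h$, the standard map is an exact map of the cylinder of the form ${\rm id}+h\,(Y,\sin x)+O(h^2)$. The upper separatrix of the pendulum is a homoclinic loop. The separatrices are nearly horizontal at $x=\pi$, so the rescaling multiplies the angle in (2.2) by a factor comparable to $1/h$:
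\[
\vartheta_h\asymp h^{-3}e^{-\pi^2/h}.
\]
Thus (8.1) applies. Returning to the variable $y$ multiplies areas by $h$. With Pesin's formula we obtain the following.

\textbf{Theorem.} \emph{There are $k_0>0$ and $c>0$ such that, for every $k$ with $0<|k|<k_0$,}
\[
{\rm area}\,\{z:\chi(z)\geq c|k|\}\ \geq\ c\,|k|^{-3/2}e^{-\pi^2/\sqrt{|k|}}
\]
\emph{and}
\[
h(f_k)\ \geq\ c\,|k|^{-1/2}e^{-\pi^2/\sqrt{|k|}}\ >\ 0 .
\]

For each of these $k$, a chaotic set of positive area therefore coexists with the invariant circles. The bound for its area has the order that the heuristic of \cite{C} predicts for the whole stochastic layer. We prove no upper bound, and $k_0$ is not explicit.

Together with \cite{O}, the theorem gives $h(f_k)>0$ outside a compact subset of $\R\setminus\{0\}$. For the intermediate parameters, Sinai's conjecture is not settled here.

\end{document}
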